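# Randomized Convex Optimization with Nearly Linear Memory Needs Nearly Quadratically Many Queries

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider minimizing a $1$-Lipschitz convex function on the $d$-dimensional unit ball to inverse-polynomial accuracy, given an exact first-order oracle. We prove that a randomized algorithm with $d^{1+\delta}$ bits of memory needs $\tilde\Omega(d^{2-7\delta/4})$ queries, for every $\delta\in[0,2/5)$. In particular, nearly linear memory forces $\tilde\Omega(d^2)$ queries. The best previous bounds in this regime were $\tilde\Omega(d^{1.5})$ for randomized algorithms and $\tilde\Omega(d^{1.6})$ for deterministic ones. The proof hides one memory barrier behind another inside a single convex function. It rests on a new lower bound for finding null vectors with matrix-vector products.

## 1 Introduction

In first-order convex optimization, an unknown $1$-Lipschitz convex function $F$ is defined on the unit ball $\mathbb B^d$. A query at $x$ returns $F(x)$ and a subgradient, and the task is to find a point whose value is within $\epsilon$ of the minimum. For $\epsilon\le1/\sqrt d$, the optimal number of queries is $\Theta(d\log(1/\epsilon))$ [NY83]. Cutting-plane methods attain it with $\tilde O(d^2)$ bits of memory [Vai96, BZJ23b]. Gradient descent stores only $\tilde O(d)$ bits, but makes $O(1/\epsilon^2)$ queries.

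Woodworth and Srebro [WS19] asked how many queries are needed when memory is limited. Marsden, Sharan, Sidford and Valiant [MSSV22] proved the first tradeoff. Blanchard, Zhang and Jaillet [BZJ23a] showed that deterministic algorithms need nearly quadratic memory to be query-optimal, and Chen and Peng [CP23] showed the same for randomized algorithms. The strongest bounds so far are due to Menart, Nikolov and Shamir [MNS26]. The table lists the query lower bounds for $S$ bits of memory, without subpolynomial factors.

| Source | Algorithms | Queries | At $S=\tilde O(d)$ |
|---|---|---|---|
| [MSSV22] | randomized | $d^{8/3}/S^{4/3}$ | $d^{4/3}$ |
| [BZJ23a] | deterministic | $d^{5/3}/S^{1/3}$ | $d^{4/3}$ |
| [CP23] | randomized | $d^{4/3}/S^{1/6}$ | $d^{7/6}$ |
| [MNS26] | randomized | $d^2/S^{1/2}$ | $d^{3/2}$ |
| [MNS26] | deterministic | $\min\{d^{8/5},\,d^{8/3}/S^{2/3}\}$ | $d^{8/5}$ |
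| Theorem 1.1 | randomized | $d^{15/4}/S^{7/4}$ | $d^2$ |

### 1.1 Our contribution

All the earlier bounds use one random matrix as a barrier, and charge at most about $d$ queries for each step of progress. For feasibility problems with a separation oracle, Blanchard [Bla24] obtained much larger bounds by nesting barriers. He also explained why nesting is difficult for convex functions: small perturbations of one stored point can reveal an entire inner layer. We overcome this difficulty for two layers.

**Theorem 1.1.** *There is an absolute constant $C$ such that the following holds for all sufficiently large $d$. Let $\epsilon=d^{-C}$ and $d\le S\le d^{7/5}/\log^4d$. Suppose a randomized first-order algorithm uses $S$ bits of memory and finds an $\epsilon$-optimal point of every $1$-Lipschitz convex function on $\mathbb B^d$ with probability at least $2/3$. Then its number of queries is at least*
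$$\frac{d^{15/4}}{S^{7/4}\log^{11}d}.$$

Queries and answers are exact real numbers. Computation between queries is unrestricted, and the algorithm may reread its random tape at no cost. The proof gives $C=1500$, which we have not tried to optimize.

With unrestricted memory, $\tilde O(d^2)$ function values suffice at this accuracy, without any gradients [LSV18]. Thus, up to logarithmic factors, restricting memory to $\tilde O(d)$ bits cancels the entire worst-case advantage of having gradients.

Theorem 1.1 does not improve on [MNS26] when $S\ge d^{7/5}$. It also does not decide whether $\mathrm{poly}(d,\log(1/\epsilon))$ queries suffice with nearly linear memory.

Section 2 gives an overview and Section 3 fixes the model. Section 4 reduces Theorem 1.1 to a *null space game*, and Section 5 proves the lower bound for that game.

### 1.2 Additional related work

**Learning and feasibility with limited memory.** Memory-sample tradeoffs are known for parity learning [Raz18] and linear regression [SSV19]. Yu and Blanchard [YB26] extend the feasibility bounds of [Bla24] to exponentially small accuracy. Lower bounds for feasibility do not imply lower bounds for convex minimization.

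**Matrix-vector lower bounds.** Conditioning a Gaussian matrix on adaptive products is a standard tool in this area [SAR18, BHSW20]. The $\Omega(d)$ bound of [BHSW20] concerns square matrices. Recent sharp bounds in terms of the condition number [DEM26, Sha26] take the dimension to be much larger than the number of products. We need a nearly linear bound for a matrix whose kernel has dimension $\Omega(d)$, with an exponentially small winning probability.

## 2 Technique overview

Write $k\approx S/d$ for the number of vectors that fit in memory. In earlier constructions, a Nemirovski function forces the algorithm to query up to about $\sqrt d$ new vectors near the kernel of a random matrix. Each batch of such vectors costs about $d$ queries. We raise the cost of a batch to about $d\sqrt{d/k}$.

### 2.1 Reduction to the null space game

Section 3 defines a distribution $\mathcal D$ on matrices with $d$ columns and at most $d/8$ rows, and a number $T_0=\Theta(d/\log^3d)$.

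**Definition 2.1 ($k$-null space game).** A subspace $X\subseteq\mathbb R^d$ is *$k$-tame for $W$* if some subspace $X_0\subseteq\mathbb R^d$ of dimension at most $3k$ satisfies
$$\operatorname{dist}(x,X_0)\le d^{30}\|Wx\|\qquad\text{for all }x\in X.$$
In the game, a matrix $W\sim\mathcal D$ is hidden from a possibly randomized player. In each of at most $T_0$ rounds, the player chooses $x$ and receives $Wx$, then chooses $y$ and receives $W^\top y$. The player wins if the span of the chosen vectors $x$ is not $k$-tame for $W$.

Our barrier uses two independent matrices $W,V\sim\mathcal D$. It approximates
$$\tfrac12\|x\|^2+\tfrac12\Gamma^2\|Wx\|^2+\tfrac12\kappa\|Vx\|^2,\qquad\Gamma\gg\kappa\gg1.$$
We want the algorithm to learn about $V$ only along approximate null vectors of $W$. Three ideas achieve this and turn it into a query bound.

**Noise.** We add smooth Gaussian noise at $J=\mathrm{poly}(d)$ length scales, measured in the norm $(\|x\|^2+\Gamma^2\|Wx\|^2)^{1/2}$. Between two queries, the noise changes much more than the $V$-term does, unless their difference is almost in $\ker W$.

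**Combs.** An algorithm with exact queries could look below the finest noise scale. We therefore replace the $V$-term by an average of $J$ piecewise linear approximations, one for each scale. Its curvature disappears gradually as one zooms in. The kinks would reveal $V$, but each has relative size $1/J$. Because the noise at different scales cancels, it can have relative size about $1/\sqrt J$ while remaining compatible with convexity. This gap hides the kinks.

**Counting pairs.** Split time into phases of about $T_0/2$ queries. By the lower bound for the game, any two phases together yield only $O(k)$ null directions of $W$. Hence $p\approx\sqrt{T_0/k}$ phases yield at most $T_0$ such directions, and they can be simulated with $T_0$ rounds of access to $V$. A second use of the game shows that they yield only $O(k)$ null directions of $V$.

### 2.2 Lower bound for the null space game

Up to a hidden rotation, a matrix from $\mathcal D$ consists of Gaussian blocks with variances $\lambda_j\in[d^{-2},1]$. For every adaptive player, the images $U_j$ of its queries in block $j$ satisfy
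$$U_j(I-\lambda_jC)=\Xi_j.$$
Here the $\Xi_j$ are Gaussian, and $C$ is one strictly triangular matrix shared by all blocks. This identity bounds the resolvent $(I-\lambda C)^{-1}$ at the points $\lambda_j$. We extend the bound to the whole interval $[d^{-2},1]$ and then extrapolate to $\lambda=0$. It follows that $C$ has few large singular values, so $U_1$ has few small ones.

### 2.3 Comparison with earlier work

Combining a Nemirovski function [Nem94] with a barrier, and counting robustly independent queries, is the approach of [MSSV22]. Reducing optimization to a game about null vectors follows [MSSV22, CP23]. Our wall function is a variant of the one in [BJLLS19], which [MNS26] brought to memory lower bounds. Nested barriers come from [Bla24].

For feasibility problems, [YB26] perturb hidden subspaces by anisotropic noise in a stretched metric. A Gaussian comparison for exact oracles appears in the nonconvex lower bounds of [ZWZ+26]. Lemma 4.5 is a finite version of Whitney's extension argument [Whi34].

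The new ingredients are the combination of noise and combs, the count over pairs of phases, and the resolvent argument.

## 3 Preliminaries

**Notation.** Throughout, $d$ is sufficiently large and logarithms are natural. We write $\|\cdot\|$ for the Euclidean or operator norm, $\sigma_i(\cdot)$ for the $i$-th largest singular value, and $\Pi_X$ for orthogonal projection onto $X$. If $f$ comes with a specified gradient or subgradient map $\nabla f$, its *tangent plane* at $x$ is $f(x)+\langle\nabla f(x),\cdot-x\rangle$. We write
$$B_f(x,x')=f(x')-f(x)-\langle\nabla f(x),x'-x\rangle.$$

We use the model of [CP23], and allow the algorithm to know the time.

**Definition 3.1 (Memory-constrained algorithm).** An instance is a $1$-Lipschitz convex function $F$ on $\mathbb B^d$ with a fixed choice of subgradient at each point. A deterministic $S$-bit algorithm keeps a state in $\{0,1\}^S$. At each time $t\in[T]$, it chooses a query in $\mathbb B^d$ as a function of $t$ and its state. It then updates its state using the value and subgradient at that query. Its output is a function of its final state. All these maps are measurable. A randomized algorithm is a distribution over deterministic ones.

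**Definition 3.2 (The distribution $\mathcal D$).** Set
$$K=\lceil\log^3d\rceil,\qquad n=\Big\lfloor\frac d{8K}\Big\rfloor,\qquad m=Kn,\qquad T_0=\Big\lfloor\frac n{10}\Big\rfloor,$$
and let $\lambda_j=d^{-2(j-1)/(K-1)}$ for $j\in[K]$. Let $\Lambda=\operatorname{diag}(\lambda_1I_n,\dots,\lambda_KI_n)$. A sample from $\mathcal D$ is $O\Lambda^{1/2}A$, where $A\in\mathbb R^{m\times d}$ has independent standard Gaussian entries and $O$ is an independent Haar-distributed orthogonal matrix.

## 4 Reduction to the null space game

Let $S$ be as in Theorem 1.1, and let $\epsilon=d^{-1500}$. The parameters for counting queries are
$$k=\lceil100S/n\rceil,\qquad\tau=\lfloor T_0/2\rfloor,\qquad p=\big\lfloor\sqrt{T_0/(6k)}\big\rfloor.$$
The parameters of the Nemirovski function and the wall are
$$\nu=\frac{\log d}{\sqrt d},\qquad N=\Big\lfloor\frac1{50\nu(6k)^{1/4}}\Big\rfloor,\qquad\rho=\nu\sqrt N,\qquad\gamma=24\nu\rho\sqrt{6k}.$$
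The parameters of the barrier are
$$\kappa=d^{70},\quad J=d^{240},\quad\alpha=\frac{d^{-24}}{\sqrt J}=d^{-144},\quad\beta=d^{-232},\quad\Gamma=d^{728},\quad L=\Gamma^2d^4.$$
Since $k=O(d^{2/5}/\log d)$, we have
$$p\ge1,\quad N\ge12k,\quad\nu\sqrt{6k}\le\frac14,\quad\gamma\ge\frac4d,\quad N\gamma\le\frac1{100\sqrt N},\quad L\epsilon\le\frac1d.\tag{1}$$

This section proves the following lemma.

**Lemma 4.1 (Reduction).** *Suppose no player wins the $k$-null space game with probability greater than $e^{-5S/2}$. Then every randomized $S$-bit algorithm that finds an $\epsilon$-optimal point with probability at least $2/3$ makes $\Omega(p\tau N/k)$ queries.*

We define a distribution over instances that does not depend on the algorithm. By averaging, it then suffices to consider a deterministic algorithm $\mathsf{ALG}$ that succeeds with probability at least $2/3$ on this distribution. At the cost of one query, its output is its last query. We may assume that it makes $T<d^2$ queries.

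### 4.1 The hard instance

All random choices below are independent. Draw $W,V\sim\mathcal D$. With $D=d+m\le2d$, define
$$\hat x=(x,\Gamma Wx)\in\mathbb R^D,\qquad\|x\|_W=\|\hat x\|.$$

**Noise.** Put $G=d^4$ and $h_j=\Gamma d^{2-5j}$ for $0\le j\le J$. For each scale $j$ and each $i\in[G]$, partition $\mathbb R^D$ into a grid of cubes
$$R=c+[0,h_j)^D,\qquad c\in h_j\big(\mathbb Z^D+(i/G)\mathbf1\big).$$
The *core* of $R$ is $c+[h_j/G,\,h_j-h_j/G]^D$.

Fix a smooth $\chi:\mathbb R\to[0,1]$ that vanishes outside $[0,1]$, equals $1$ on $[1/G,1-1/G]$, and has $|\chi^{(l)}|=O(G^l)$ for $l\le3$. Give each cube a standard Gaussian vector $g_R=(g_R^0,g_R^1)\in\mathbb R\times\mathbb R^D$, and set
$$\ell_R(w)=h_j^2g_R^0+h_j\langle g_R^1,w-c\rangle,\qquad\psi_R(w)=\ell_R(w)\prod_{a=1}^D\chi\Big(\frac{w_a-c_a}{h_j}\Big).$$
Let $\psi_j$ be the sum of $\psi_R$ over all cubes of all $G$ grids at scale $j$. This sum is locally finite. Define
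$$\psi=\alpha\sum_{j=0}^J\psi_j,\qquad P(w)=\tfrac12\|w\|^2+B_\psi(0,w).$$

**Combs.** Draw $\theta_{j,a}$ uniformly from $[0,1)$ for $j\in[J]$ and $a\in[m]$. Let $\phi_{j,a}$ be the piecewise linear interpolant of $t^2/2$ with breakpoints $2^{-j}(\mathbb Z+\theta_{j,a})$. It is convex, and its right derivative satisfies
$$|\phi'_{j,a}(t)-t|\le2^{-j}/2.\tag{2}$$
Define
$$q(x)=q_{V,\theta}(x)=\frac1J\sum_{j=1}^J\sum_{a=1}^m\phi_{j,a}\big((Vx)_a\big),$$
and define $\nabla q$ using these right derivatives. The *ideal barrier* is
$$Q(x)=P(\hat x)+\kappa B_q(0,x).$$

**Making the barrier convex.** The function $P$ may fail to be convex at rare points. Let $\mathcal B\subseteq\mathbb R^D$ be the ball of radius $h_0$ about the origin. Call $w\in\mathcal B$ *regular* if
$$|B_\psi(w,w')|\le\tfrac14\|w'-w\|^2\qquad\text{for all }w'\in\mathcal B.$$
The tangent plane of $P$ at a regular point lies below $P$ on $\mathcal B$. Let $\bar P$ be the supremum of all these tangent planes. Then $\bar P$ is convex and $\bar P\le P$ on $\mathcal B$. At a regular point $w$, we have $\bar P(w)=P(w)$ and $\nabla P(w)\in\partial\bar P(w)$. Set
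$$\bar Q(x)=\bar P(\hat x)+\kappa B_q(0,x).$$

**The objective.** Write $z=z(x)$ for the first $\lfloor d/2\rfloor$ coordinates of $x$. Draw a uniformly random orthonormal sequence $v_1,\dots,v_N$ in $\mathbb R^{\lfloor d/2\rfloor}$. The wall function is
$$\omega(z)=\max\big\{\langle y,z\rangle:\ \|y\|\le1,\ |\langle y,v_i\rangle|\le\nu\text{ for all }i\in[N]\big\}.$$
The hard function is
$$F(x)=\frac1L\max\Big\{\bar Q(x)-2,\ \ \frac{\omega(z)}\rho-2,\ \ \max_{i\in[N]}\big(\langle v_i,z\rangle-i\gamma\big)\Big\}.\tag{3}$$
Call the draw *good* if $\|W\|,\|V\|\le d$, the origin is regular, and $\|g_R\|\le d^2\sqrt J$ for every cube meeting $\mathcal B$. If the draw is not good, take $F=0$ instead.

**First-order oracle.** The oracle returns a subgradient of the first term that attains the maximum in (3), breaking ties in the last term by the smallest index. For $\omega$ it uses the maximizer $y$ of least norm. For $\bar P$ it uses $\nabla P$ at regular points, and the subgradient of least norm elsewhere.

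The *ideal oracle* uses formula (3) with $Q$ and $\nabla Q$ in place of $\bar Q$ and its subgradient. It is defined for every draw. The *ideal execution* is the execution of $\mathsf{ALG}$ with this oracle.

### 4.2 Passing to the ideal oracle

**Lemma 4.2.** *The function $F$ is convex and $1$-Lipschitz on $\mathbb B^d$. With probability $1-o(1)$, the draw is good and the execution of $\mathsf{ALG}$ on $F$ equals the ideal execution.*

*Proof.* For a cube at scale $j$ and $l\le3$, the $l$-th derivative of its cutoff product has norm at most $(d^5/h_j)^l$. The product rule gives
$$\|\nabla^l\psi_R\|\le d^{17}h_j^{2-l}\|g_R\|.\tag{4}$$
At most $e^{Jd^2}$ cubes meet $\mathcal B$. Each has $\|g_R\|>d^2\sqrt J$ with probability at most $e^{-Jd^4/3}$, so with probability $1-o(1)$ none does. Each point lies in $G$ cubes per scale. Therefore, on $\mathcal B$,
$$\|\nabla^l\psi_j\|\le d^{23}\sqrt J\,h_j^{2-l}\qquad(l\le3).\tag{5}$$

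Fix $w\in\mathcal B$. By (4), each entry of a partial sum $\sum_{j\le i}\nabla^2\psi_j(w)$ is a centered Gaussian of variance at most $Jd^{40}$. Except with probability $e^{-d^3}$, all these entries are at most $d^{22}\sqrt J$ in absolute value, and then
$$\Big\|\sum_{j\le i}\nabla^2\psi_j(w)\Big\|\le2d^{23}\sqrt J\qquad\text{for all }i.\tag{6}$$

We claim that (5) and (6) make $w$ regular. Let $w'\in\mathcal B$ and $r=\|w'-w\|$. At the scales with $h_j\ge r$, expand $\psi_j$ to second order. By (6), the quadratic terms total at most $d^{23}\sqrt Jr^2$ in absolute value. By (5), the remainders total at most $d^{23}\sqrt J\sum r^3/(6h_j)\le d^{23}\sqrt Jr^2$. At the scales with $h_j<r$, the gradient bound in (5) gives a total of at most $2d^{23}\sqrt J\,r\sum h_j\le4d^{23}\sqrt Jr^2$. Hence
$$|B_\psi(w,w')|\le6\alpha d^{23}\sqrt J\,r^2\le r^2/4,$$
which proves the claim.

By Lemma A.1, $\|W\|,\|V\|\le d$ with probability $1-o(1)$. In that case $\hat x\in\mathcal B$ for every $x\in\mathbb B^d$. The possible queries of $\mathsf{ALG}$ form a fixed set of at most $T2^S$ points, and $W$ is independent of the noise. By a union bound, with probability $1-o(1)$ the origin is regular and so is $\hat x$ for every possible query $x$. The two oracles agree on all such queries.

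Finally, $F$ is a maximum of convex functions. For a good draw, (5) gives $\|\nabla P\|\le2h_0$ on $\mathcal B$, and (2) gives $\|\nabla q(x)-\nabla q(0)\|\le2d^2$ on $\mathbb B^d$. The Lipschitz constant of $\bar Q$ is thus at most $2h_0(1+\Gamma d)+2\kappa d^2\le L$. The other two terms have Lipschitz constants at most $1/\rho$ and $1$. ∎

### 4.3 Progress requires many independent queries

Call a query $x$ *admissible* if $Q(x)\le3$ and $\omega(z)\le3\rho$. The last term of (3) is less than $1$ on $\mathbb B^d$, so the ideal oracle uses it only at admissible queries.

**Lemma 4.3.** *With probability $1-o(1)$, the following holds. If $\mathsf{ALG}$ succeeds, then the ideal execution contains admissible queries $x^{(1)},\dots,x^{(N)}$, in this order, such that*
$$\operatorname{dist}\big(x^{(i)},\operatorname{span}\{x^{(j)}:\max(1,i-6k)\le j<i\}\big)\ge1/d\qquad\text{for all }i.$$

*Proof.* Let $\Pi_i$ project onto the orthogonal complement of $v_1,\dots,v_i$. Let $\omega_i$ be the wall defined using only $v_1,\dots,v_i$.

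Consider an auxiliary execution with a counter, initially $1$. Suppose a query $x$ is made while the counter is $i\le N$. It is the *$i$-th hit*, denoted $x^{(i)}$, if
$$Q(x)\le3,\qquad\omega_i(z)\le3\rho,\qquad\langle v_i,z\rangle\le-\gamma/2.$$
A hit increments the counter. Each query is then answered by the ideal oracle, using only those $v_j$ whose index is at most the updated counter.

Condition on $Q$. The queries made while the counter is $i$ are determined by $v_1,\dots,v_i$, as is the event that one of them is a hit. Once hit $i-1$ has occurred, define
$$Y_i=\Pi_{i-1}\operatorname{span}\{z(x^{(j)}):\max(1,i-6k)\le j<i\},$$
with $Y_1=\{0\}$. This subspace is determined by $v_1,\dots,v_{i-1}$. Apply Lemma A.1(c) to each query and to an orthonormal basis of each $Y_i$. With probability $1-o(1)$, both of the following hold.

* **(a)** A query made while the counter is $i$ satisfies $|\langle v_j,z\rangle|\le\nu\|\Pi_iz\|$ for all $j>i$.
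* **(b)** $\|\Pi_{Y_i}v_i\|\le\nu\sqrt{6k}$ whenever $Y_i$ is defined.

*The auxiliary execution is the ideal execution.* Consider a query made while the counter is $i\le N$. Let $y$ be the maximizer of least norm for $\omega_i(z)$. Then $\Pi_iy$ is a nonnegative multiple of $\Pi_iz$, so (a) shows that $y$ satisfies the remaining constraints too. Thus $\omega_i,\dots,\omega_N$ give the same value and subgradient at $z$.

Taking $y$ in the direction of $\Pi_iz$ shows that $\omega_i(z)\ge\|\Pi_iz\|$. An admissible query therefore satisfies
$$\|\Pi_iz\|\le3\rho,\qquad|\langle v_j,z\rangle|\le3\nu\rho<\gamma/2\quad(j>i).\tag{7}$$
If it is not a hit, piece $i$ of the last term of (3) strictly exceeds all later pieces. If it is a hit and $i<N$, piece $i+1$ strictly exceeds all later pieces. So the omitted vectors never affect an answer.

*Success requires $N$ hits.* Assume the event of Lemma 4.2. Stack the Gaussian factors of $W$ and $V$, and split the columns as $[A_1,A_2]$, where $A_1$ acts on $z$. There are at most $d/4$ rows. By Lemma A.1(a), with probability $1-o(1)$ we have $\|A_1\|\le2\sqrt d$ and $\sigma_{2m}(A_2)\ge\sqrt d/10$. Put
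$$z^*=-\frac1{25\sqrt N}\sum_iv_i,\qquad x^*=(z^*,-A_2^+A_1z^*).$$
Then $\|x^*\|\le1$ and $Wx^*=Vx^*=0$. Consequently $\bar Q(x^*)\le3/4$. Also $\omega(z^*)\le\rho$, so $LF(x^*)\le-1/(25\sqrt N)$.

An $\epsilon$-optimal last query thus has $LF(x)\le-1/(50\sqrt N)$. It is admissible, and (1) gives $\langle v_j,z\rangle\le-\gamma$ for every $j$. By (7), the counter is at least $N$ when this query is made. If the counter equals $N$, the query is a hit.

*The hits are independent.* For the $i$-th hit, write $z'=\Pi_{i-1}z=-av_i+\Pi_iz$, where $a\ge\gamma/2$. By (b), (7) and (1),
$$\operatorname{dist}(z',Y_i)\ge|\langle z',v_i-\Pi_{Y_i}v_i\rangle|\ge a-\nu\sqrt{6k}\,(a+3\rho)\ge\frac{3a}4-\frac\gamma8\ge\frac\gamma4\ge\frac1d.$$
The linear map $x\mapsto\Pi_{i-1}z(x)$ does not increase distances, so the lemma follows. ∎

### 4.4 Simulating the barrier

In this subsection, fix $v_1,\dots,v_N$ and a matrix $W$ with $\|W\|\le d$.

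A set $X\subseteq\mathbb B^d$ *exposes* $(V,\theta)$ if there are distinct $x,x'\in X$ and indices $j,a$ such that

* $2^{-j}\ge d^8\|x-x'\|_W$, and
* the closed interval between $(Vx)_a$ and $(Vx')_a$ contains a breakpoint of $\phi_{j,a}$.

**Lemma 4.4.** *Let $\|V\|\le d$ and $|X|\le d^2$.*

1. *For fixed $V$ and $X$, the probability over $\theta$ that $X$ exposes $(V,\theta)$ is at most $d^{-2}$.*
2. *Suppose $X$ does not expose $(V,\theta)$. For $x,x'\in X$, put $u=x'-x$, $r=\|u\|_W$ and $\mu(r)=|\{j\in[J]:2^{-j}<d^8r\}|/J$. Then*
$$\|\nabla q(x')-\nabla q(x)-\mu(r)V^\top Vu\|\le\frac{d^{10}r}J,\qquad\Big|B_q(x,x')-\frac{\mu(r)}2\|Vu\|^2\Big|\le\frac{d^{10}r^2}J.$$
*If $\mu(r)=0$, then $q$ has the same tangent plane at $x$ and $x'$.*

*Proof.* For a pair at distance $r$ and given $j,a$, the interval contains a breakpoint with probability at most $dr2^j$. The sum over the scales with $2^{-j}\ge d^8r$ is at most $2d^{-7}$. Summing over $a$ and over pairs proves the first claim.

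For the second claim, the scales with $2^{-j}\ge d^8r$ contribute nothing to the gradient difference or to $B_q$. At each other scale, compare $\phi_{j,a}$ with $t^2/2$. By (2), the error is at most $2^{-j}$ in the derivative difference and at most $2^{-j}|(Vu)_a|$ in the remainder $B$. These values of $2^{-j}$ sum to at most $2d^8r$. The bounds follow from $2\sqrt m\|V\|\le d^2$. ∎

The next lemma shows that a small change in the noise coefficients absorbs a change of comb function. For a finitely supported coefficient vector $g^*$, let $\psi^*$ denote the noise function built from $g^*$ in place of $g=(g_R)_R$.

**Lemma 4.5 (Absorption).** *Let $x_0=0,x_1,\dots,x_t\in\mathbb B^d$, with $t<d^2$, expose neither $(V,\theta)$ nor $(V',\theta')$. Suppose that $\|V\|,\|V'\|\le d$, and that every difference $u$ of two of these points satisfies*
$$\|(V^\top V-V'^\top V')u\|\le d^2\beta\|u\|_W.$$
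*Put $f=\kappa B_{q_{V,\theta}}(0,\cdot)-\kappa B_{q_{V',\theta'}}(0,\cdot)$. Then there is $g^*$ with $\|g^*\|\le1/d$ such that $x\mapsto B_{\psi^*}(0,\hat x)$ has the same value and gradient as $f$ at every $x_s$.*

*Proof.* Let $\Delta_s$ be the tangent plane of $f$ at $x_s$, viewed as an affine function of the first $d$ coordinates of $\mathbb R^D$. Then $\Delta_0=0$. Put $\eta=\kappa(2d^{10}/J+d^2\beta)\le\alpha d^{-15}$. For $r=\|x_s-x_{s'}\|_W$, Lemma 4.4 gives
$$\|\nabla\Delta_s-\nabla\Delta_{s'}\|\le\eta r,\qquad|\Delta_s(\hat x_s)-\Delta_{s'}(\hat x_s)|\le\eta r^2.\tag{8}$$
It also gives $\Delta_s=\Delta_{s'}$ when $r\le\sqrt Dh_J$, since $\mu(r)=0$ in that case.

At each scale, choose a grid in which every $\hat x_s$ lies in a core. Such a grid exists because each coordinate of each point rules out at most two grids, and $2Dd^2<G$. The chosen grids induce nested partitions of the points. Indeed, a cube at scale $j+1$ has diameter $\sqrt Dh_{j+1}<2h_j/G$, whereas distinct cores at scale $j$ are at least $2h_j/G$ apart.

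Call the smallest index in an occupied cube its *leader*. Consider an occupied cube $R$ of the chosen grid at scale $j$, with leader $s$. Let $s'$ be the leader of the cube containing $\hat x_s$ at scale $j-1$, and let $s'=0$ if $j=0$. Choose $g^*_R$ so that
$$\alpha\ell_R=\Delta_s-\Delta_{s'}.$$
Set all other coefficients to zero.

We have $\|x_s-x_{s'}\|_W\le d^6h_j$. By (8), the gradient of $\Delta_s-\Delta_{s'}$ has norm at most $\eta d^6h_j$, and its value at the corner of $R$ is at most $2\eta d^{12}h_j^2$ in absolute value. Hence $\|g_R^*\|\le3\eta d^{12}/\alpha\le3d^{-3}$. A leader remains a leader at all finer scales, so each index $s$ accounts for at most one cube with $s\ne s'$. Thus $\|g^*\|\le3d^{-3}\sqrt t\le1/d$.

On its core, a cutoff product has value $1$ and gradient $0$. The tangent plane of $\psi^*$ at $\hat x_s$ therefore telescopes to $\Delta_{s''}$, where $s''$ leads the cube containing $\hat x_s$ at scale $J$. This plane equals $\Delta_s$. In particular, the tangent plane at the origin is zero, and the lemma follows. ∎

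**The simulator.** A *run* is an execution of $\mathsf{ALG}$ over consecutive times, started at a specified time and memory state. Number its queries $x_1,x_2,\dots$, and put $x_0=0$. Since the $v_i$ are fixed, the run is determined by the *barrier answers* $a_t=(Q(x_t),\nabla Q(x_t))$.

Define the *revealed subspace* $E$ of the run as follows. Initially $E=\{0\}$. After $x_t$ is chosen, check whether some difference $u$ of two points among $x_0,\dots,x_t$ satisfies
$$\operatorname{dist}(u,E)>\beta\|u\|_W.\tag{9}$$
If so, add the lexicographically first such difference to $E$, and repeat until none remains. Call the resulting subspace $E_t$.

For given query points, we can write $a_s=M_sg+b_s$. The linear map $M_s$ involves finitely many coefficients and does not depend on $(V,\theta)$. The vector $b_s$ is the value and gradient of $\frac12\|x\|_W^2+\kappa B_q(0,x)$ at $x_s$. Let $M$ be the stack of $M_1,\dots,M_{t-1}$, and put $\Pi=I-M^+M$. Given $(V,\theta)$ and the previous answers, the ideal answer $a_t$ has the law of
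$$b_t+M_tM^+(a_{<t}-b_{<t})+M_t\Pi g',\tag{10}$$
where $g'$ is a fresh standard Gaussian vector.

At step $t$, the simulator sets $V_t=\Pi_{VE_t}V$. It picks the first rational vector $\theta_t$, in a fixed enumeration, such that $x_0,\dots,x_t$ do not expose $(V_t,\theta_t)$. When $\|V\|\le d$, such a vector exists by Lemma 4.4, because non-exposure is an open condition. If none exists, the choice is arbitrary. The simulator then samples from (10), with *all* of $b_1,\dots,b_t$ recomputed from $(V_t,\theta_t)$.

The simulator never uses $\theta$. It uses $V$ only through the products $Vu$ and $V^\top(Vu)$, for the vectors $u$ added to $E$.

**Lemma 4.6 (Simulation).** *Fix $\theta$ and $V$ with $\|V\|\le d$. Stop both the ideal and the simulated run as soon as $x_0,\dots,x_t$ expose $(V,\theta)$, before $x_t$ is answered. Every event $\mathcal E$ determined by the stopped transcript satisfies*
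$$\Pr_{\rm ideal}[\mathcal E]\le\sqrt{e\Pr_{\rm sim}[\mathcal E]}.$$

*Proof.* The matrix $V^\top V-V_t^\top V_t=V^\top(I-\Pi_{VE_t})V$ has norm at most $d^2$ and vanishes on $E_t$. No difference satisfies (9) for $E_t$. So Lemma 4.5 applies at every step before stopping. If $b'_s$ denotes the simulator's version of $b_s$ at step $t$, we obtain a vector $g^*$ with
$$\|g^*\|\le1/d,\qquad b_s-b'_s=M_sg^*\quad(s\le t).$$
For the same history, the means of the two laws in (10) differ by $M_tg^*-M_tM^+Mg^*=M_t\Pi g^*$. The two laws are therefore the images of $\mathcal N(g^*,I)$ and $\mathcal N(0,I)$ under one affine map. Their likelihood ratio has second moment at most $e^{\|g^*\|^2}\le e^{1/d^2}$ under the simulated law.

There are fewer than $d^2$ steps. The likelihood ratio of the stopped transcript thus has second moment at most $e$, and Cauchy–Schwarz finishes the proof. ∎

### 4.5 Little progress is made in each window

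Divide time into *phases* of $\tau$ queries, and group them into *windows* of $p$ phases. The last phase and the last window may be shorter. Each window of the ideal execution is a run, so it has a final revealed subspace. From now on, assume the hypothesis of Lemma 4.1.

**Lemma 4.7.** *With probability $1-o(1)$, the revealed subspace of every window has dimension at most $T_0$.*

*Proof.* Fix all the randomness except $W$. One round of the game suffices to answer an ideal query: $Wx$ determines $\hat x$, and one product with $W^\top$ then determines $\nabla Q(x)$. Running two given phases from two given memory states is therefore a valid player.

Take a union bound over the phases and states. Except with probability $T^24^Se^{-5S/2}=o(1)$, the queries of any two phases of the ideal execution span a subspace that is $k$-tame for $W$.

Consider one window. Sum the subspaces $X_0$ from Definition 2.1 over all pairs of its phases, allowing the two phases to coincide. The sum $X^*$ has dimension at most $3kp^2$. Each vector $u$ added to $E$ lies in the span of the queries of one such pair. By (9), it satisfies $\|u\|>\beta\Gamma\|Wu\|$. Hence
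$$\operatorname{dist}(u/\|u\|,X^*)\le\frac{d^{30}}{\beta\Gamma}<\frac{\beta^2}d.$$
Also by (9), $u/\|u\|$ has distance greater than $\beta$ from the span of the previously added vectors. Lemma A.3 gives $\dim E\le6kp^2\le T_0$. ∎

**Lemma 4.8.** *With probability $1-o(1)$, the revealed subspace of every window is $k$-tame for $V$.*

*Proof.* Fix the $v_i$ and a matrix $W$ with $\|W\|\le d$. First apply Lemma 4.6 to the entire execution, for a fixed $V$ with $\|V\|\le d$. The queries of the unstopped simulation are independent of $\theta$. By Lemma 4.4, they and the origin expose $(V,\theta)$ with probability at most $d^{-2}$. In the ideal execution, exposure therefore has probability at most $2/d$.

Next fix a window and a starting memory state. Let $\mathcal E$ be the event that $\|V\|\le d$, the run is never stopped, and its revealed subspace has dimension at most $T_0$ but is not $k$-tame for $V$. A player in the game for $V$ can run the simulator, and quit if more than $T_0$ rounds would be needed. This player wins whenever $\mathcal E$ occurs in the simulation. Averaging Lemma 4.6 over $(V,\theta)$ and using Jensen's inequality gives
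$$\Pr_{\rm ideal}[\mathcal E]\le\sqrt e\,e^{-5S/4}.$$
There are at most $T2^S$ choices of window and starting state. So with probability $1-o(1)$, none of these events occurs.

With probability $1-o(1)$, we also have $\|W\|,\|V\|\le d$, no exposure in the ideal execution, and the conclusion of Lemma 4.7. The lemma follows. ∎

*Proof of Lemma 4.1.* With positive probability, $\mathsf{ALG}$ succeeds and the conclusions of Lemmas 4.2, 4.3 and 4.8 all hold. Fix such a draw.

Let $x$ be an admissible query. Since the origin is regular, $P(\hat x)\ge\frac14\|x\|_W^2$. Since also $B_q\ge0$, the bound $Q(x)\le3$ gives $\|x\|_W\le4$ and $B_q(0,x)\le3/\kappa$. By (2),
$$B_q(0,x)\ge\tfrac12\|Vx\|^2-d^2/J.$$
Thus $\|Vx\|\le d^{-34}$.

Let $E$ be the revealed subspace of the window containing $x$, and let $X_0$ witness that $E$ is $k$-tame for $V$. The difference $x-x_0=x$ does not satisfy (9), so $\operatorname{dist}(x,E)\le4\beta$. Therefore
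$$\operatorname{dist}(x,X_0)\le4\beta+d^{30}(d^{-34}+4d\beta)<d^{-3}.$$
If this window contained $6k+1$ of the queries in Lemma 4.3, the first $6k+1$ of them would contradict Lemma A.3 with $a=1/d$. Each window therefore contains at most $6k$ of them, and
$$N\le6k\lceil T/(p\tau)\rceil.$$
Since $N\ge12k$, we conclude that $T\ge p\tau N/(12k)$. ∎

## 5 Lower bound for the null space game

**Theorem 5.1.** *For all sufficiently large $d$ and every integer $1\le k\le T_0/2$, a player wins the $k$-null space game with probability at most $e^{-kn/40}$.*

*Proof of Theorem 1.1.* For $k=\lceil100S/n\rceil$, Theorem 5.1 supplies the hypothesis of Lemma 4.1. The number of queries is then
$$\Omega\Big(\frac{p\tau N}k\Big)=\Omega\Big(\frac{n^{3/2}\sqrt d}{k^{7/4}\log d}\Big)=\Omega\Big(\frac{d^{15/4}}{S^{7/4}\log^{43/4}d}\Big).$$
For large $d$, this exceeds the stated bound. ∎

### 5.1 A normal form for adaptive players

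Write $W=O\Lambda^{1/2}A$. Since $\|Wx\|=\|\Lambda^{1/2}Ax\|$, winning depends only on $A$ and the chosen vectors $x_t$.

We first remove $O$ by sampling it as it is used. At any time, $O$ is known on a subspace $Z$, and is a uniformly random isometry from $Z^\perp$ onto $(OZ)^\perp$. Draw independent standard Gaussian vectors $\zeta_1,\dots,\zeta_{T_0}\in\mathbb R^m$ in advance.

* To answer $x_t$, add $\Lambda^{1/2}Ax_t$ to $Z$, and map the new direction, if there is one, to a random unit vector orthogonal to the old $OZ$.
* To answer $y_t$, suppose it has a nonzero component orthogonal to $OZ$. Take the normalization of $\Pi_{Z^\perp}\zeta_t$ as the preimage of that component's direction, and add it to $Z$.

This procedure produces the correct joint law of $A$ and the transcript. Throughout, $O^\top y_t$ lies in the span of the vectors $\Lambda^{1/2}Ax_s$ and $\zeta_s$ for $s\le t$. All answers can therefore be generated from
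$$Ax_s,\qquad A^\top\Lambda Ax_s,\qquad A^\top\Lambda^{1/2}\zeta_s.$$

Condition on the $\zeta_s$. Rotations within the $K$ blocks preserve the law of $A$ and commute with $\Lambda$. So we may assume that every $\zeta_s$ is supported on the first $T_0$ coordinates of each block. Reveal those rows of $A$, and condition on them and on all randomness other than the remaining rows.

From now on, $A$ denotes the remaining Gaussian matrix, whose blocks $A_j$ have $n-T_0$ rows each. We restrict $\Lambda$ accordingly. We are left with a deterministic player who learns only $Ax$ and $A^\top\Lambda Ax$ for each query $x$. By linearity, and by adding queries if necessary, we may assume that it asks exactly $T_0$ orthonormal vectors $e_1,\dots,e_{T_0}$. It suffices to show that their span is $k$-tame. Let
$$U_j=A_j[e_1,\dots,e_{T_0}].$$

**Lemma 5.2.** *On an enlarged probability space, there are standard Gaussian matrices $\Xi_j\in\mathbb R^{(n-T_0)\times T_0}$ and a strictly upper triangular matrix $C$ such that*
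$$U_j(I-\lambda_jC)=\Xi_j\qquad\text{for all }j\in[K].$$

*Proof.* Let $u_t=Ae_t$ and $Y_t=\operatorname{span}\{\Lambda u_s:s<t\}$. Before round $t$, the player has observed $A$ on $e_1,\dots,e_{t-1}$ and $A^\top$ on $Y_t$. Conditioned on these observations, the block of $A$ between the two orthogonal complements is still standard Gaussian. Hence $\Pi_{Y_t^\perp}u_t$ is a standard Gaussian vector in $Y_t^\perp$.

Add an independent standard Gaussian vector in $Y_t$, and call the sum $\xi_t$. Given the past, $\xi_t$ is standard Gaussian, so the $\xi_t$ are independent. Moreover $u_t-\xi_t\in Y_t$, which means that
$$u_t=\xi_t+\sum_{s<t}C_{st}\Lambda u_s$$
for some coefficients $C_{st}$. Restricting this identity to block $j$ proves the lemma. ∎

The matrix $C$ may depend on the $\Xi_j$. The argument below allows any such dependence.

### 5.2 Bounding the resolvent

Put $r=2k$. For a matrix $X$, let $\wedge^iX$ be its matrix of $i\times i$ minors, and define
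$$\pi(X)=\prod_{i\le r}\max\{1,\sigma_i(X)\}=\max_{0\le i\le r}\|\wedge^iX\|.$$
Then $\pi(XY)\le\pi(X)\pi(Y)$. For square $X$, also $\pi(X-I)\le2^r\pi(X)$.

**Lemma 5.3.** *Except with probability $e^{-kn/40}$, the following hold for all $j$.*

1. *$\sigma_{k+1}(U_j)\le3\sqrt d$ and $\|U_j\|\le d^2$.*
2. *At most $k$ singular values of $\Xi_j$ are below $\sqrt n/4$.*
3. *$\Xi_j$ has full column rank and $\pi(\Xi_j^+)\le d^r$.*

*Proof.* We have $\sigma_i(U_j)\le\sigma_i(A)$. The set of matrices of norm at most $2\sqrt d$ has Gaussian measure at least $1/2$. If $\sigma_{k+1}(A)>3\sqrt d$, then $A$ has Frobenius distance greater than $\sqrt{kd}$ from this set. By Lemma A.1, that has probability at most $e^{-kd/2}$. Also $\Pr[\|A\|>d^2]\le e^{-d^3}$.

Similarly, the smallest singular value of $\Xi_j$ is at least $\sqrt n/2$ with probability at least $1/2$. If the second claim fails, $\Xi_j$ has distance greater than $\sqrt{kn}/4$ from that set. This has probability at most $e^{-kn/32}$.

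Full column rank holds almost surely. Each principal minor of $(\Xi_j^\top\Xi_j)^{-1}$ is a ratio of Gram determinants. By Gram–Schmidt, it is a product of reciprocals of independent $\chi^2$ variables, each with $f\ge0.8n$ degrees of freedom. For $l=\lfloor n/5\rfloor$,
$$\mathbb E\big[(\chi_f^2)^{-l}\big]=\prod_{i=1}^l(f-2i)^{-1}\le1.$$
So each such minor exceeds $d^k$ with probability at most $d^{-kl}$. There are at most $d^{2k}$ principal minors of order at most $r$. If none exceeds $d^k$, then for every $i\le r$,
$$\|\wedge^i\Xi_j^+\|^2\le\operatorname{tr}\wedge^i\big((\Xi_j^\top\Xi_j)^{-1}\big)\le d^{3k}.$$

The total failure probability is at most $e^{-kd/2}+e^{-d^3}+K(e^{-kn/32}+d^{2k-kl})\le e^{-kn/40}$. ∎

To pass from the points $\lambda_j$ to an interval, we use the following deterministic fact.

**Lemma 5.4.** *Let $H$ be a nilpotent matrix with $\sigma_{r+1}(H)\le R_0$, where $R_0\ge1$. For $|t|\le1/(4R_0)$,*
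$$\pi\big((I-tH)^{-1}\big)\le16^r\pi(H)^3.$$

*Proof.* Use the singular value decomposition to write $H=H_0+H_1$, where $H_1$ carries the top $r$ singular values and $\|H_0\|\le R_0$. For complex $t$ with $|t|\le1/(2R_0)$, we have $\|(I-tH_0)^{-1}\|\le2$ and
$$I-tH=(I-tH_0)(I-Z(t)),\qquad Z(t)=t(I-tH_0)^{-1}H_1.$$
The matrix $Z(t)$ has rank at most $r$, and $\sigma_i(Z(t))\le\sigma_i(H)$. The product of any subcollection of the singular values of $I-Z(t)$ is therefore at most $\Theta=2^r\pi(H)$.

The function $\varphi(t)=\det(I-Z(t))$ is holomorphic, and it has no zeros because $\det(I-tH)=1$. Also $\varphi(0)=1$ and $|\varphi|\le\Theta$. Apply Harnack's inequality to the nonnegative harmonic function $\log\Theta-\log|\varphi|$. On the disc of half the radius, this function is at most $3\log\Theta$. Hence $|\varphi|\ge\Theta^{-2}$ there.

A product of singular values of $(I-Z(t))^{-1}$ equals the complementary product for $I-Z(t)$, divided by $|\varphi(t)|$. It is thus at most $\Theta^3$. The factor $(I-tH_0)^{-1}$ contributes at most $2^r$ more. ∎

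### 5.3 Analysis

*Proof of Theorem 5.1.* Assume the conclusions of Lemma 5.3, and put $R(\lambda)=(I-\lambda C)^{-1}$. By Lemma 5.2, $R(\lambda_j)=\Xi_j^+U_j$. Hence
$$\sigma_{r+1}(R(\lambda_j))\le\sigma_{k+1}(\Xi_j^+)\,\sigma_{k+1}(U_j)\le12\sqrt{d/n},\qquad\pi(R(\lambda_j))\le d^{3r}.$$
The matrix $H_j=R(\lambda_j)-I$ is strictly upper triangular. It satisfies $\sigma_{r+1}(H_j)\le R_0:=40\sqrt K$ and $\pi(H_j)\le2^rd^{3r}$.

Every $\lambda\in[d^{-2},1]$ can be written as $(1+t)\lambda_j$ for some $j$, with
$$|t|\le\frac{2\log d}{K-1}\le\frac1{4R_0}.$$
Since $I-\lambda C=(I-\lambda_jC)(I-tH_j)$, Lemma 5.4 gives
$$\pi(R(\lambda))\le128^rd^{12r}\le d^{13r}.$$
The identity $R(\lambda)CR(\lambda)=(R(\lambda)-I)R(\lambda)/\lambda$ now yields
$$\big\|\wedge^r\big(R(\lambda)CR(\lambda)\big)\big\|\le d^{2r}\,2^r\,d^{26r}\le d^{29r}\qquad\text{for all }\lambda\in[d^{-2},1].\tag{11}$$

Because $\det(I-\lambda C)=1$, each minor of $R(\lambda)$ equals, up to sign, a complementary minor of $I-\lambda C$. It is therefore a polynomial in $\lambda$ of degree at most $T_0$. By Cauchy–Binet, the matrix in (11) is a polynomial of degree at most $2T_0\le d$. Its value at $\lambda=0$ is $\wedge^rC$. Pair it with arbitrary unit vectors and apply Lemma A.2 to obtain
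$$\sigma_r(C)^r\le\|\wedge^rC\|\le e^3d^{29r}.$$
Thus $\sigma_r(C)\le d^{30}$.

Finally, $\lambda_1=1$, so $U_1=\Xi_1(I-C)^{-1}$. At most $2k$ singular values of $(I-C)^{-1}$ are below $1/(1+d^{30})$, and at most $k$ singular values of $\Xi_1$ are below $\sqrt n/4$. Hence at most $3k$ singular values of $U_1$ are below $d^{-30}$.

Let $X_0$ be the span of the corresponding right singular vectors, mapped into $\mathbb R^d$ by $[e_1,\dots,e_{T_0}]$. Every $x$ in the span of the queries satisfies
$$\operatorname{dist}(x,X_0)\le d^{30}\|A_1x\|\le d^{30}\|Wx\|.$$
The span is $k$-tame, so the player loses. ∎

## A Useful lemmas

The first lemma collects standard facts. See [DS01] for the concentration bounds. Part (d) is Mirsky's inequality.

**Lemma A.1.**

* **(a)** *An $a\times b$ standard Gaussian matrix with $a\ge b$ has all its singular values in $[\sqrt a-\sqrt b-t,\ \sqrt a+\sqrt b+t]$ with probability at least $1-2e^{-t^2/2}$.*
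* **(b)** *A standard Gaussian vector has distance greater than $t$ from a given set of Gaussian measure at least $1/2$ with probability at most $e^{-t^2/2}$.*
* **(c)** *If $v$ is a uniformly random unit vector in $\mathbb R^a$ and $u$ is a fixed unit vector, then $\Pr[|\langle u,v\rangle|>t]\le2e^{-at^2/2}$.*
* **(d)** *Matrices $X,Y$ of the same shape satisfy $\sum_i(\sigma_i(X)-\sigma_i(Y))^2\le\|X-Y\|_F^2$.*

**Lemma A.2.** *If a real polynomial of degree at most $d$ is bounded by $1$ in absolute value on $[d^{-2},1]$, then its absolute value at $0$ is at most $e^3$.*

*Proof.* Rescale the interval to $[-1,1]$. The origin moves to a point of absolute value $1+s$, where $s=2/(d^2-1)$. By the extremal property of Chebyshev polynomials, the value there is at most $\cosh(d\operatorname{arcosh}(1+s))\le e^{d\sqrt{2s}}\le e^3$. ∎

**Lemma A.3.** *Let $u_1,\dots,u_l\in\mathbb B^d$, and suppose each has distance at least $a>0$ from the span of its predecessors. If all lie within distance $b<a^2/d$ of a subspace of dimension $s$, then $l\le2s$.*

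*Proof.* The vectors are linearly independent, so $l\le d$. The product of the singular values of $[u_1,\dots,u_l]$ is at least $a^l$. Every singular value is at most $\sqrt l$, and all but $s$ of them are at most $b\sqrt l$. If $l>2s$, then, since $b<1$,
$$a^l\le l^{l/2}b^{\,l-s}\le(db)^{l/2}<a^l,$$
a contradiction. ∎
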